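\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\sK{{\cal K}}
\newcommand\sO{{\cal O}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bC{{\mathbb C}}
\newcommand\bH{{\mathbb H}}
\newcommand\bP{{\mathbb P}}
\newcommand\zed{{\mathbb Z}}
\newcommand\NE{\overline{NE}}
\newcommand\NS{{\rm NS}}
\newcommand\nd{{\rm nd}}
\newcommand\df{{\rm def}}
\newcommand\vol{{\rm vol}}
\newcommand\Sym{{\rm Sym}}
\newcommand\ddbar{i\partial\overline\partial}
\newcommand\proof{\noindent{\bf Proof.\ }}
\newcommand\qed{\hspace*{\fill}Q.E.D.\vskip12pt plus 1pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{notations}[theorem]{Notations}

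\begin{document}
\title{Rational points on the boundary of the dual K\"ahler cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Every curve in a compact K\"ahler manifold $X$ of dimension $n$ gives a rational point of the dual K\"ahler cone $\sK^*(X)\subset H^{n-1,n-1}(X)$. One would like to know how much geometry can be recovered from such a point. A surface with a rational {\it interior} point is projective [Hu99], [OP00]. Oguiso and Peternell [OP04] proved that a threefold with an effective curve in the interior has algebraic dimension $a(X)\geq 2$, provided it is not simple non-Kummer. Lin [Li24] replaced the curve by any rational interior class. He also showed in all dimensions that such a class makes the Albanese torus projective, and $X$ itself if $c_1(X)=0$. Simple non-Kummer threefolds have since been excluded by the abundance theorem, see (1.6).

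These results say nothing about the boundary, which is where the curves of the familiar non-algebraic manifolds lie. It is not even clear that a non-zero rational boundary point forces $X$ to contain a curve, because the Hodge conjecture for curve classes fails on K\"ahler threefolds. In this paper we drop the assumption that the point is interior. Let $\nd(\alpha)$ be the numerical dimension of a nef class $\alpha$, and define the {\it defect} of $\gamma\in\sK^*(X)$ by
$$\df(\gamma)=\max\{\nd(\alpha)\ \vert\ \alpha\in\overline{\sK(X)},\ \alpha\cdot\gamma=0\}.$$
The interior points are the points of defect $0$.

\begin{problem} Let $\gamma$ be any rational point of $\sK^*(X)$. Does $\gamma$ come from curves? How algebraic is $X$ in terms of $\df(\gamma)$?
\end{problem}

For threefolds the answer is complete. We write $\NE(X)$ for the closed convex cone generated by the classes of curves.

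\begin{theorem} Let $X$ be a smooth compact K\"ahler threefold.
\begin{description}
\item{(1)} There is a holomorphic map $\phi:X\to Z$ onto a normal compact K\"ahler space whose fibers are exactly the maximal connected Moishezon subspaces of $X$.
\item{(2)} Every rational point of $\sK^*(X)$ lies in $\NE(X)$.
\item{(3)} $\dim Z$ is the minimal defect of a rational point of $\sK^*(X)$.
\end{description}
The same holds in any dimension $n$ if $a(X)\geq n-1$, if $X$ fibers over a curve with projective general fiber, or if $X$ is a generically finite image of a compact K\"ahler manifold of maximal Albanese dimension.
\end{theorem}

Thus a rational point of defect $k$ forces $X$ to be covered by Moishezon subvarieties of codimension at most $k$. The map $\phi$ is an everywhere holomorphic model of Campana's algebraic coreduction [Ca81].

\begin{corollary} A smooth compact K\"ahler threefold $X$
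\begin{description}
\item{(1)} contains a curve iff $\sK^*(X)$ has a non-zero rational point;
\item{(2)} is covered by curves iff there is a rational point of defect $\leq 2$;
\item{(3)} is projective or fibers holomorphically over a curve with Moishezon fibers iff there is a rational point of defect $\leq 1$;
\item{(4)} is projective iff there is a rational point of defect $0$.
\end{description}
\end{corollary}

The hypotheses of [OP04] and [Li24] belong to the extreme case (4). The other three cases concern the boundary and are our main object. The algebraic dimension cannot take the place of $\dim Z$, since the cone and its rational points do not determine it (5.3).

The defect of a curve is bounded by its normal bundle.

\begin{theorem} Let $C$ be a smooth curve in a compact K\"ahler manifold $X$.
\begin{description}
\item{(1)} If $N_C$ has an ample (or zero) subbundle with nef quotient of rank $s$, then $\df([C])\leq s$.
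\item{(2)} Let $\dim X=3$. If every holomorphic function on a connected neighborhood of $C$ is constant, for instance if $H^0(C,S^kN_C^*)=0$ for all $k\geq 1$, then $X$ is projective.
\end{description}
\end{theorem}

The case $s=0$ of (1) is Conjecture 0.3 of [OP04]. Its analogue for the Mori cone of a projective manifold is due to Ottem [Ot16]. Part (2) does not require $[C]$ to be interior: it applies, for example, when $C$ has positive genus and $N_C$ is a sum of two very general line bundles of degree $0$.

Some restriction on $X$ is necessary in (0.2).

\begin{theorem} There is a compact K\"ahler fivefold which contains a smooth curve of defect $4$, but in which almost every point lies on no curve. In every dimension $n\geq 5$, both (0.2)(1) and the covering property stated after (0.2) fail.
\end{theorem}

We do not know whether these statements hold in dimension $4$, nor whether (0.2)(2) holds in all dimensions.

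To prove (0.2) we look for a map with Moishezon fibers which contracts all rational points of $\sK^*(X)$. In sect.~2 we show that such a map suffices, and we explain how maps descend from generically finite covers. In sect.~3 we construct the map in three basic situations, to which classification theory reduces all threefolds.

\tableofcontents

\section{Preliminaries}

We fix the notation and state the results which will be used. Manifolds are connected, complex spaces are reduced, and $X$ is a compact K\"ahler manifold of dimension $n\geq 2$.

\begin{notations} {\rm (1) $H^{1,1}$ is the space of real $(1,1)$-classes and $\sK(X)$ the K\"ahler cone. For $\alpha$ nef and $\omega$ K\"ahler, $\nd(\alpha)$ is the largest $k$ with $\alpha^k\omega^{n-k}>0$.

(2) We identify $H^{2n-2}(X)$ with $H_2(X)$. By [DP04], the points of $\sK^*(X)$ are the classes of positive closed currents of bidimension $(1,1)$; see [OP04, 1.8].

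(3) $T(X)\subset H^2(X,\bQ)$ is the smallest Hodge substructure whose complexification contains $H^{2,0}$. Equivalently, it is the annihilator of the Hodge classes in $H_2(X,\bQ)$. So $T(X)_\bR$ vanishes on all rational points of $\sK^*(X)$, and $g^*T(X)\subset T(Y)$ for every holomorphic map $g:Y\to X$ of compact K\"ahler manifolds.}
\end{notations}

\begin{definition} {\rm A compact complex space is {\it Moishezon} if its irreducible components are bimeromorphic to projective varieties. A proper holomorphic map, not necessarily surjective, is {\it Moishezon} if it is bimeromorphic over the target to a projective morphism.}
\end{definition}

Subspaces and images of Moishezon spaces are Moishezon, and K\"ahler Moishezon manifolds are projective. Any two points of a connected Moishezon space are joined by a chain of curves. A proper map from a manifold is Moishezon if it is generically finite onto its image, or if some line bundle is ample on a smooth fiber. By Hironaka's Chow lemma [Hi75], the preimage of a Moishezon space under a Moishezon map is Moishezon.

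For K\"ahler forms on singular spaces we refer to Varouchas [Va89, II], who proves the following; compare [Li24, 2.1, 2.2].

\begin{theorem} Let $M$ be a normal compact space with a K\"ahler form $\kappa$.\\
(1) Every space finite over $M$ is K\"ahler.\\
(2) Consider the locally defined functions $m_1+\dots+m_d\mapsto\sum\varphi(m_i)$ on $\Sym^dM$, where $\varphi$ is a potential of $\kappa$ near the points $m_i$. After adding one continuous function defined on all of $\Sym^dM$, they become the local potentials of a K\"ahler form $\kappa_d$.
\end{theorem}

The next result is the version of the Demailly--P\u aun criterion due to Collins and Tosatti [CT16, Theorem 1.1].

\begin{theorem} Let $E\subset X$ be a compact analytic set, $\omega$ a K\"ahler form and $\theta$ a smooth closed real $(1,1)$-form. Suppose that $\int_W\theta^k\wedge\omega^{\dim W-k}>0$ for all irreducible $W\subset E$ and $1\leq k\leq\dim W$. Then $\theta+\ddbar u>0$ near $E$ for some smooth function $u$.
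\end{theorem}

\begin{theorem} (1) A class in $H^2(X,\bQ)$ which vanishes on desingularisations of all components of a compact analytic set $E$ vanishes on $E$.\\
(2) Let $f:X\to S$ be surjective with connected fibers, $S$ a projective manifold. Then $H^1(X,\bQ)$ maps onto the monodromy invariants in the $H^1$ of a general fiber.\\
(3) If moreover $S$ is a curve, the sheaves $R^qf_*\sO_X$ are locally free.
\end{theorem}

Parts (1) and (2) are Deligne's [De, 8.2.7 and 4.1.1]; the mixed Hodge theory needed in the K\"ahler case is in [Fu80]. Part (3) follows by relative duality from the torsion freeness of $R^qf_*K_X$ [Ta95].

Finally we need Fujiki's classification [Fu83], in the form given in [Li24, Proposition 2.13]. There it is assumed that $X$ is not simple non-Kummer. That assumption always holds, by abundance for K\"ahler threefolds ([CHP16], completed in [DO], [GP25]).

\begin{theorem} A compact K\"ahler threefold with $a(X)\leq 1$ is bimeromorphic to a finite quotient of one of the following:\\
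(1) a $\bP_1$-fibration over a K\"ahler surface, or the product of a K\"ahler surface and a curve;\\
(2) a fibration over a curve whose general fiber is an abelian surface;\\
(3) a smooth isotrivial fibration in $2$-tori over a curve;\\
(4) a torus.
\end{theorem}

\section{Moishezon fibers and generically finite covers}

In this section $M$ is a normal compact space with a K\"ahler form $\kappa$.

\begin{definition} {\rm A holomorphic map $f:X\to M$ {\it contracts} $\gamma\in\sK^*(X)$ if $f^*\kappa\cdot\gamma=0$. It is {\it good} if its fibers are Moishezon and it contracts every rational point of $\sK^*(X)$.}
\end{definition}

This does not depend on $\kappa$, as any two K\"ahler forms are comparable. The next two statements are a relative version of a result of Boucksom [Bo02a, 1.2.13]: on a projective manifold, the N\'eron--Severi part of a K\"ahler class is K\"ahler.

\begin{lemma} For every $\beta\in H^{1,1}$ there is $\beta'\in H^{1,1}$ with $\beta-\beta'\in T(X)_\bR$ such that $g^*\beta'\in\NS(V)_\bR$ for all holomorphic maps $g:V\to X$ from projective manifolds.
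\end{lemma}

\proof Let $R$ be the quotient of $H^2(X,\bQ)$ by the intersection of the kernels of all these $g^*$. Finitely many $g$ suffice, so $R$ embeds in a sum of polarizable Hodge structures and is semisimple. Write $R=\overline T\oplus R_0$, where $\overline T$ is the image of $T(X)$. Then $R_0$ is a quotient of $H^2(X,\bQ)/T(X)$, hence of pure type $(1,1)$. Lift the $\overline T$-component of $\beta$ to a $(1,1)$-class $\tau\in T(X)_\bR$ and put $\beta'=\beta-\tau$. Every $g^*$ factors through $R$ and maps $R_0$ to $\NS(V)_\bQ$. \qed

\begin{proposition} Let $f:X\to M$ have Moishezon fibers. Let $\beta\in H^{1,1}$ satisfy $\beta\cdot C\geq\omega\cdot C$ for some K\"ahler class $\omega$ and all curves $C$. Then $\beta'+mf^*\kappa$ is a K\"ahler class for $m\gg0$.
\end{proposition}

\proof Let $W$ be an irreducible subvariety of a fiber, of dimension $d>0$, and let $g:V\to W$ be a projective desingularisation. The class $D=g^*\beta'$ lies in $\NS(V)_\bR$, and $D\cdot\Gamma\geq g^*\omega\cdot\Gamma$ for all $\Gamma\in\NE(V)$. In particular $D$ is nef. The class $g^*\omega$ is nef with positive top power, hence big [DP04]. Choose an ample $\bQ$-class $H$ such that $g^*\omega-H$ is pseudo-effective. Taking $\Gamma=D^{k-1}H^{d-k}$ we get
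$$D^kH^{d-k}\geq g^*\omega\cdot D^{k-1}H^{d-k}\geq D^{k-1}H^{d-k+1}.$$
Therefore $D^k(g^*\omega)^{d-k}\geq D^kH^{d-k}\geq H^d>0$ for $1\leq k\leq d$.

Let $\theta$ be a smooth form in the class $\beta'$. By (1.4), $M$ has a finite open cover $(U_j)$ with $\theta+\ddbar u_j>0$ on $f^{-1}(U_j)$. Let $(\rho_j)$ be the pull-back to $X$ of a subordinate smooth partition of unity, and put $u=\sum\rho_ju_j$. Then
$$\theta+\ddbar u=\sum\rho_j(\theta+\ddbar u_j)+\sum\big(2\,{\rm Re}(i\partial\rho_j\wedge\overline\partial u_j)+u_j\,\ddbar\rho_j\big).$$
The first sum is at least $2c\,\omega$ for some $c>0$. The forms $i\partial\rho_j\wedge\overline\partial\rho_j$ and $\pm\ddbar\rho_j$ are bounded by a multiple of $f^*\kappa$. So by Cauchy--Schwarz the second sum is at least $-c\,\omega-mf^*\kappa$ for large $m$. \qed

\begin{corollary} If $X$ admits a good map, then (1) and (2) of Theorem 0.2 hold for $X$, and $\df(\gamma)\geq\dim Z$ for all rational $\gamma\in\sK^*(X)$.
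\end{corollary}

\proof Let $f:X\to M$ be good and let $\phi:X\to Z$ be its Stein factorisation. The space $Z$ is K\"ahler by (1.3). The fibers of $\phi$ are connected and Moishezon. Since $\phi$ contracts every curve, it maps every connected Moishezon subspace to a point. This is (1).

Let $\gamma\in\sK^*(X)$ be rational, and let $\beta\in H^{1,1}$ be non-negative on all curves. For $\omega$ K\"ahler and $\epsilon>0$, (2.3) gives
$$(\beta+\epsilon\omega)\cdot\gamma=\big((\beta+\epsilon\omega)'+mf^*\kappa\big)\cdot\gamma\geq0.$$
Hence $\beta\cdot\gamma\geq0$, and $\gamma\in\NE(X)$ by duality. Finally, $f^*\kappa$ is nef of numerical dimension $\dim Z$ and vanishes on $\gamma$. \qed

The classification describes $X$ only up to modifications and finite covers, and a point of $\sK^*(X)$ need not pull back to a point of the dual K\"ahler cone. We therefore push maps down.

\begin{proposition} Let $\pi:Y\to X$ be a surjective generically finite map of degree $d$ between compact K\"ahler manifolds, and let $f:Y\to M$ contract all curves. Then there is a holomorphic map
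$$f^\pi:X\to\Sym^dM$$
such that the cycle $f^\pi(x)$ has support $f(\pi^{-1}(x))$, and $(f^\pi)^*\kappa_d$ represents the class $\pi_*f^*\kappa$. In particular this class is nef. If $f$ has Moishezon fibers, so does $f^\pi$.
\end{proposition}

\proof Let $Y\to Y'\to X$ be the Stein factorisation. The fibers of $Y\to Y'$ are connected and Moishezon, so $f$ is constant on them and descends to $Y'$. The fibers of the finite map $Y'\to X$, counted with multiplicity, define a holomorphic map $X\to\Sym^dY'$. Composing with $\Sym^dY'\to\Sym^dM$ gives $f^\pi$.

The function $\sum\varphi(m_i)$ of (1.3) pulls back to $\pi_*(\varphi\circ f)$, which is a local potential of the current $\pi_*f^*\kappa$. So this current differs from $(f^\pi)^*\kappa_d$ by $\ddbar$ of a global function. The fiber of $f^\pi$ over $m_1+\dots+m_d$ is contained in $\pi(f^{-1}(m_1))$, which gives the last assertion. \qed

\section{Rational points and algebraicity}

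We now construct good maps. The dimension is arbitrary until the end of the section.

\begin{theorem} Let $\pi:Y\to X$ be a surjective generically finite map of compact K\"ahler manifolds. Then $X$ admits a good map in each of the following cases:\\
(a) $Y$ fibers over a curve with projective general fiber;\\
(b) $Y$ has a Moishezon map to a compact K\"ahler surface;\\
(c) $Y$ has a Moishezon map to a torus.
\end{theorem}

We treat the three cases in (3.2)--(3.4). For non-algebraic fibrations in abelian varieties over a curve and for non-algebraic tori, the absence of rational interior points was shown by Lin [Li24].

\begin{proposition} Let $f:X\to B$ be a map with connected fibers onto a smooth curve, and suppose that the fibers over a dense subset of $B$ are projective. Then all fibers are Moishezon. If $X$ is not projective, the class of a fiber lies in $T(X)$.
\end{proposition}

\proof (I) Let $\Delta\subset B$ be a disc and $F$ a smooth projective fiber over a point of $\Delta$. Consider the Hodge substructure
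$$P=\{x\in H^2(X,\bQ)\ :\ x\vert_F\in\NS(F)_\bQ\}.$$
Its part $P^{2,0}$ consists of the $2$-forms which vanish on $F$. If $\omega$ is K\"ahler, the class $\omega'$ of (2.2) lies in $P_\bR$, and $\omega'\vert_F$ is ample by Kleiman's criterion. So some $\eta\in P$ is ample on $F$.

The kernel of restriction is the same for all smooth fibers, so $\eta^{0,2}$ vanishes on all of them. As $R^2f_*\sO_X$ is locally free (1.5), $\eta$ has image zero in
$$H^2(f^{-1}(\Delta),\sO)=H^0(\Delta,R^2f_*\sO_X).$$
Thus a multiple of $\eta$ is the class of a line bundle on $f^{-1}(\Delta)$ which is ample on $F$. Hence $f$ is Moishezon over $\Delta$. Since $\Delta$ is arbitrary, all fibers are Moishezon.

(II) Let $W\subset P$ be the smallest Hodge substructure with $P^{2,0}\subset W_\bC$. Clearly $W\subset T(X)$. We claim that $W$ vanishes on all fibers and that
$$x\,y\,z=0\quad\mbox{for all }x,y,z\in W.\eqno(*)$$
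Let $\sigma\in P^{2,0}$ and let $\sum m_iE_i$ be a fiber. For $n\geq3$ we have
$$\sum m_i\int_{E_i}\sigma\wedge\overline\sigma\wedge\omega^{n-3}=\int_F\sigma\wedge\overline\sigma\wedge\omega^{n-3}=0.$$
So $\sigma$ vanishes on a desingularisation of each $E_i$; for $n=2$ this is trivial. By minimality the same is true of $W$. By (1.5)(1), $W$ vanishes on every fiber, hence on the preimage of a neighborhood of every point of $B$.

Since $B$ is a real surface, this cover of $B$ has a refinement made of three families of pairwise disjoint open sets. So $X$ is the union of three open sets, on each of which $W$ vanishes. This implies $(*)$.

(III) Suppose that $[F]\notin T(X)$. By (I) and (2.3), $P_\bR$ contains a K\"ahler class, which we now call $\omega$. As $P/W$ has type $(1,1)$, we can perturb $\omega$ so that its image in $(P/W)_\bR$ is rational. The affine space $\omega+W_\bR$ is then defined over $\bQ$, and so is the function $v(y)=y^n$ on it. Both are invariant under the circle action given by $t^{p-q}$ on $H^{p,q}$. By $(*)$,
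$$v(\omega+x)=\omega^n+n\,\omega^{n-1}x+\binom n2q(x),\qquad q(x)=\omega^{n-2}x^2.$$

The form $q$ is positive definite on the real part of $W^{2,0}\oplus W^{0,2}$, which is $q$-orthogonal to $W^{1,1}_\bR$. The space $W^{1,1}_\bR$ is $q$-orthogonal to the isotropic vector $[F]$ and does not contain it. By the Hodge index theorem, $q$ is negative definite there. So $q$ is non-degenerate on $W_\bR$, and $v$ has exactly one critical point $\eta_0$.

This point solves a linear system over $\bQ$, so it is rational. It is fixed by the circle, so it has type $(1,1)$. Moreover $\eta_0\vert_F=\omega\vert_F$. Hence a multiple of $\eta_0$ is the class of a line bundle on $X$ which is ample on $F$. Then $f$ is Moishezon and $X$ is projective. \qed

\begin{lemma} Every compact K\"ahler surface $S$ has a map $h:S\to M$ with Moishezon fibers to a normal compact K\"ahler space $(M,\kappa)$ such that the class of $h^*\kappa$ lies in $T(S)_\bR$.
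\end{lemma}

\proof If $a(S)=2$, let $M$ be a point. If $a(S)=1$, apply (3.2) to the elliptic fibration. If $a(S)=0$, we may assume $S$ minimal. Then $S$ is a torus or a K3 surface and $\NS(S)$ is negative definite. The only curves are finitely many $(-2)$-curves $C_i$. Let $h:S\to M$ contract them to rational double points.

Let $\alpha$ be the component of a K\"ahler class $\omega$ in $T(S)_\bR=\NS(S)_\bR^\perp$. Then $\alpha^2=\alpha\cdot\omega>0$. Choose $E=\sum a_iC_i$ with small $a_i>0$ and $E\cdot C_i<0$ for all $i$. By [DP04], $\alpha-E$ contains a K\"ahler form $\omega_1$.

Near a singular point $p\in M$, the form $\omega_1$ on $M\setminus\{p\}$ has a plurisubharmonic potential $\varphi$, as one sees on the local smooth cover. We have $\ddbar(\varphi\circ h)=\omega_1+[E]$, because the two sides agree outside the $C_i$ and have degree $0$ on them. So $\varphi$ tends to $-\infty$ at $p$. Replace $\varphi$ by a regularised maximum of $\varphi$ and $\psi-c$, where $\psi$ is smooth and strictly plurisubharmonic and $c\gg0$. This gives a K\"ahler form $\kappa$ on $M$ with $h^*\kappa$ in the class $\alpha$. \qed

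For tori a class in $T(X)_\bR$ is not always available (5.2), and the rationality of the given point has to be used.

\begin{proposition} Let $\pi:Y\to X$ be as in (3.1) and let $a:Y\to A$ be a Moishezon map to a torus. Let $A_0\subset A$ be the largest abelian subvariety and $f:Y\to A/A_0$ the induced map. Then $f^\pi$ is defined and good.
\end{proposition}

\proof A curve in $A$ lies in a translate of the image of its Jacobian, hence of $A_0$. So $f$ contracts all curves, and its fibers are Moishezon. By (2.5) we only need to show that $f^\pi$ contracts a given rational $\gamma\in\sK^*(X)$.

Put $V=H_1(A,\bQ)$ and $V_0=H_1(A_0,\bQ)$, and consider the Hodge class
$$\delta=a_*\pi^*\gamma\in H_2(A,\bQ)=\textstyle\bigwedge^2V.$$
We view it as a hermitian form on the dual of $V_\bR$. Let $\overline\delta$ be its image in $\bigwedge^2(V/V_0)$. For each K\"ahler class $\kappa$ on $A/A_0$ we have $\kappa\cdot\overline\delta=\pi_*f^*\kappa\cdot\gamma\geq0$ by (2.5). So $\overline\delta$ is semi-positive, and we must show that it is zero.

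Let $V_1/V_0$ be the image of $\overline\delta:(V/V_0)^*\to V/V_0$. It is a rational Hodge substructure, so $V_1$ belongs to a subtorus $A_1\supset A_0$. The bivector $\overline\delta$ is a positive definite element of $\bigwedge^2(V_1/V_0)$. We claim that
$$\delta\in\textstyle\bigwedge^2V_1.\eqno(**)$$

Let $h:Y\to A/A_1$ be the induced map and $\psi=h^\pi$. The image of $\delta$ in $H_2(A/A_1)$ is zero, so $\psi$ contracts $\gamma$ by (2.5). Let $\Theta$ be a positive closed current in the class $\gamma$. It vanishes on the pull-back of a K\"ahler form by $\psi$. By Cauchy--Schwarz, $d(\rho\circ\psi)\wedge\Theta=0$ for every smooth function $\rho$ on the target of $\psi$. A partition of unity therefore writes $\Theta$ as a finite sum of {\it closed} currents, each with compact support in a set $\psi^{-1}(U)$, with $U$ as small as we like.

Now let $\xi\in H^1(A/A_1)\subset H^1(A)$ and $\zeta\in H^1(A)$. For small $U$, the map $h$ sends $\pi^{-1}\psi^{-1}(U)$ into a disjoint union of balls, on which $\xi$ is exact. So $\pi_*a^*(\xi\wedge\zeta)$ is exact on $\psi^{-1}(U)$. It follows that
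$$(\xi\wedge\zeta)\cdot\delta=\pi_*a^*(\xi\wedge\zeta)\cdot\gamma=0,$$
which is $(**)$.

Choose a positive definite Hodge class $\delta_0\in\bigwedge^2V_0$. As a form on the dual of $V_{1,\bR}$ it is semi-positive, and $\delta$ is positive definite on its kernel. Hence $\delta+m\delta_0$ is a polarization of the dual torus of $A_1$ for large integers $m$. So $A_1$ is abelian, $A_1=A_0$ and $\overline\delta=0$. \qed

\noindent{\bf Proof of (3.1).} Case (c) is (3.4). In cases (a) and (b) there is a map $f:Y\to M$ with Moishezon fibers such that the class of $f^*\kappa$ lies in $T(Y)_\bR$. Indeed, in case (a) we use (3.2), or the constant map if $Y$ is projective, and in case (b) we compose with the map of (3.3). Such an $f$ contracts all curves. For rational $\gamma\in\sK^*(X)$, the class $\pi^*\gamma$ is a Hodge class, so $\pi_*f^*\kappa\cdot\gamma=f^*\kappa\cdot\pi^*\gamma=0$. By (2.5), $f^\pi$ is good. \qed

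It remains to find the cover $Y$.

\begin{lemma} Let $f:X\to S$ be a map with connected fibers onto a projective manifold. Suppose that the general fiber $F$ is bimeromorphic to a torus and that the Hodge structure on $H^1(F)$ is locally constant. Then $X$ has a generically finite cover $Y$ of maximal Albanese dimension.
\end{lemma}

\proof The monodromy on $H^1(F,\zed)$ preserves the Hodge decomposition and the real polarization given by a K\"ahler class of $X$, so it is finite. Choose a generically finite map $S'\to S$ from a projective manifold which trivialises it. We may assume that $S'$ has maximal Albanese dimension: take a generically finite rational map from $S'$ to a product of projective lines, and pull back the cover given by a product of elliptic curves.

Let $Y$ be a K\"ahler desingularisation of the main component of $X\times_SS'$. By (1.5)(2), the holomorphic $1$-forms on a general fiber extend to $Y$. Together with the $1$-forms from $S'$ they generate $\Omega^1_Y$ at a general point. \qed

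\begin{proposition} If $a(X)=n-1$, then $X$ has a cover of type (a) or (c) in (3.1).
\end{proposition}

\proof After blowing up, the algebraic reduction is an elliptic fibration $f:X\to S$ over a projective manifold [Ue75, 12.4], and the $j$-invariant is a holomorphic map $S\to\bP_1$. If $j$ is constant, we apply (3.5). Otherwise let $S\to B$ be the Stein factorisation of $j$. For general $b\in B$ let $g:X_b\to S_b$ be the restriction of $f$. We show that $X_b$ is projective.

(I) Every holomorphic $2$-form $\sigma$ on $X$ restricts on $X_b$ to a pull-back from $S_b$. To see this, write $X$ over a small open set $U$ of regular values as the quotient of $U\times\bC$ by $z\mapsto z+1$ and $z\mapsto z+\tau(s)$. Write $\sigma=\theta\wedge dz+\sigma_0$, where $\theta$ and $\sigma_0$ do not involve $dz$. Invariance shows that $\theta$ is doubly periodic, hence independent of $z$, and that
$$\sigma_0(z+1)=\sigma_0(z),\qquad\sigma_0(z+\tau)=\sigma_0(z)-\theta\wedge d\tau.$$
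So $\partial\sigma_0/\partial z$ is doubly periodic, hence independent of $z$, and it is zero by the first equation. The second equation now gives $\theta\wedge d\tau=0$. Therefore $\theta$ vanishes on $S_b$, and $\sigma\vert_{X_b}=g^*\sigma_b$ over a dense open subset of $S_b$. The form $\sigma_b$ extends holomorphically to $S_b$: up to a constant it is the $\overline\partial$-closed $(2,0)$-current $g_*(\sigma\wedge\omega)$, where $\omega$ is a K\"ahler form.

(II) We use a device of Claudon and H\"oring [CH24]. Let $\eta$ be the restriction to $X_b$ of a class in $H^2(X,\bQ)$ of degree $e>0$ on the elliptic fibers. By (I), $\eta=\eta^{1,1}+g^*(\sigma_b+\overline\sigma_b)$ for some $\sigma_b$. The $(2,0)$-part of $g_*(\eta^2)$ is then $2e\,\sigma_b$. So
$$\eta-\frac1{2e}\,g^*g_*(\eta^2)$$
is a rational $(1,1)$-class of degree $e$ on the fibers. Hence $g$ is Moishezon and $X_b$ is projective. \qed

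\noindent{\bf Proof of (0.2).} We first check that $X$ has a good map. If $X$ is projective, the constant map is good. The three cases of arbitrary dimension are covered by (3.1) and (3.6). This leaves threefolds with $a(X)\leq1$. Let $Y$ be a K\"ahler modification of the space listed in (1.6), chosen so that it maps holomorphically to $X$.

In case (1), the map from $Y$ to the surface is Moishezon; for a $\bP_1$-fibration use $-K_Y$. So (3.1)(b) applies. Case (2) falls under (3.1)(a). Case (3) falls under (3.1)(c) by (3.5), and case (4) does so directly.

By (2.4) it only remains to find a rational point of defect at most $c=\dim Z$. If $c=n$, take $\gamma=0$. Otherwise a general fiber $F$ of $\phi$ is a projective manifold with trivial normal bundle. Let $C\subset F$ be a smooth complete intersection curve of very ample divisors. Then $N_{C/F}\subset N_{C/X}$ is ample or zero, with trivial quotient of rank $c$. So $\df([C])\leq c$ by (4.1) below, whose proof is independent of this section. \qed

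Corollary 0.3 follows at once. For the converse directions in (2)--(4), note that $\phi$ contracts every connected Moishezon subspace.

\section{Boundary points and the normal bundle}

Here we prove (0.4). We use the volume of $(1,1)$-classes [Bo02b]. It is continuous, vanishes on the boundary of the pseudo-effective cone, and equals $\beta^n$ for K\"ahler $\beta$. On the N\'eron--Severi space of a projective manifold it is the usual volume.

We also need the following theorem of Witt Nystr\"om [WN24]. Let $\beta$ be big and let $E$ be a smooth connected hypersurface which is not contained in the non-K\"ahler locus of $\beta$. Then $\vol(\beta+tE)$ is differentiable at $t=0$, and the derivative is $n$ times the restricted volume of $\beta$ along $E$. In particular the derivative is at most $n\,\vol(\beta\vert_E)$.

\begin{theorem} Let $C\subset X$ be a smooth curve with an exact sequence of vector bundles $0\to N^+\to N_C\to Q\to0$, where $N^+$ is ample of rank $r\geq0$ and $Q$ is nef of rank $s$. Then $\df([C])\leq s$.
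\end{theorem}

\proof Let $\mu:\hat X\to X$ be the blow-up of $C$, with exceptional divisor $E$. Put $\xi=-E\vert_E$ and let $l$ be the class of a fiber of $E\to C$.

(I) The bundle $S^kN_C^*$ has a filtration with quotients $S^i(N^+)^*\otimes S^{k-i}Q^*$. Their maximal slopes are at most $-i\epsilon$ for a fixed $\epsilon>0$. A bundle on $C$ of maximal slope $\leq b$ has at most $b+1$ times its rank independent sections for integers $b\geq0$, and none if the maximal slope is negative.

Let $L$ be a line bundle of degree $b\geq0$. Only the quotients with $i\leq b/\epsilon$ contribute to $H^0(S^kN_C^*\otimes L)$. For $s=0$ this space is therefore zero when $k>b/\epsilon$. For $s\geq1$ its dimension is $O((b+1)^{r+1}(k+1)^{s-1})$. Since $\dim E=r+s$, we obtain for real $b,\lambda>0$:
$$\begin{array}{ll}\vol(bl+\lambda\xi)=0&\mbox{if }s=0\mbox{ and }\lambda>b/\epsilon,\\[2pt]\vol(bl+\lambda\xi)\leq{\rm const}\cdot b^{r+1}\lambda^{s-1}\quad&\mbox{if }s\geq1.\end{array}$$

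(II) Let $\alpha$ be nef with $\alpha\cdot C=0$, let $\omega$ be K\"ahler, and put $\beta_t=\omega+t\alpha$ for $t\geq1$. The degree $b=\beta_t\cdot C$ does not depend on $t$. Let $\lambda_t$ be the largest number for which $\mu^*\beta_t-\lambda_tE$ is pseudo-effective. Intersecting with the $(n-1)$-st power of a K\"ahler class of $\hat X$ shows that $\lambda_t=O(t)$.

By maximality and Siu's theorem, a positive current in $\mu^*\beta_t-\lambda_tE$ has generic Lelong number $0$ along $E$. For small $\lambda>0$ the class $\mu^*\beta_t-\lambda E$ is K\"ahler. Taking convex combinations, we see that for $0<\lambda<\lambda_t$ this class contains a K\"ahler current with generic Lelong number $0$ along $E$. So $E$ is not in its non-K\"ahler locus. The theorem of Witt Nystr\"om and (I) give
$$\beta_t^n\leq n\int_0^{\lambda_t}\vol(bl+\lambda\xi)\,d\lambda=O(t^s).$$
The left side is a polynomial in $t$ of degree $\nd(\alpha)$. Hence $\nd(\alpha)\leq s$. \qed

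\begin{corollary} Let $C$ be a smooth curve in a compact K\"ahler threefold $X$.\\
(1) If $N_C$ is nef, then $X$ is covered by curves.\\
(2) If $N_C$ is nef of positive degree, then $X$ is projective or fibers over a curve with Moishezon fibers.\\
(3) If $X$ is not projective, then some connected neighborhood of $C$ carries a non-constant holomorphic function, and $H^0(C,S^kN_C^*)\neq0$ for some $k\geq1$.
\end{corollary}

\proof For (1) and (2) combine (4.1) and (0.3). In (2), take for $N^+$ the first step of the Harder--Narasimhan filtration.

In (3) we have $\dim Z>0$, and $\phi(C)$ is a point $z$. Let $u$ be a non-zero germ in the maximal ideal of $\sO_{Z,z}$. Then $u\circ\phi$ vanishes on $C$, but not identically. Its leading term along $C$ is a non-zero section of some $S^kN_C^*$. \qed

The proof of (3) applies to all manifolds in (0.2).

\section{Examples, and failure in dimension five}

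We begin with the proof of (0.5). The manifold is a Kuga fiber variety over a Shimura curve, with the complex structure rotated in the unitary factor of the local system. The choice of rotation is the usual genericity argument for twistor families.

\begin{example} {\rm Let $D$ be a quaternion algebra over $\bQ(\sqrt2)$ with $D_\bR=M_2(\bR)\times\bH$, and let $\Lambda\subset D$ be an order. Let $\Gamma$ be a torsion free subgroup of finite index in the norm one units of $\Lambda$. It acts freely and cocompactly on the upper half plane ${\cal H}$. Put
$$X=(\Gamma\ltimes\Lambda)\backslash({\cal H}\times M_2(\bR)\times\bH),$$
where $\Gamma$ acts on $D_\bR$ by left multiplication and $\Lambda$ by translation.

(I) {\it The K\"ahler structure.} On ${\cal H}\times M_2(\bR)$ take the complex coordinates $\tau$ and $z_k=u_k-\tau v_k$, where $(u_k,v_k)$, $k=1,2$, are the columns. On $\bH$ take right multiplication by a unit imaginary quaternion $j$. The group acts holomorphically, so $X$ is a smooth family of $4$-tori over a compact curve $B$. The forms
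$$dv_k\wedge du_k=\frac{i}{2\,{\rm Im}\,\tau}(dz_k+v_kd\tau)\wedge\overline{(dz_k+v_kd\tau)}$$
are invariant. So are the constant $2$-forms $\theta_q(x,y)={\rm Re}(xq\overline y)$ on $\bH$, for imaginary $q$. The form $\theta_j$ is the flat K\"ahler form of $\bH$, and $\theta_q$ has type $(2,0)+(0,2)$ for $q\perp j$. Thus
$$\theta=dv_1\wedge du_1+dv_2\wedge du_2+\theta_j$$
is a closed semi-positive form of rank $4$ on $X$, positive on the fibers. Adding a K\"ahler form of $B$ gives a K\"ahler form on $X$.

(II) {\it The zero section $C$ has defect $4$.} Since $\theta\vert_C=0$, the defect is at least $4$. Fiberwise multiplication by $m\geq1$ is a surjective self-map of $X$, hence bijective on $H_2(X,\bQ)$. It fixes $C$ and maps every curve of $m$-torsion points onto $C$. So the classes of all torsion curves are positive multiples of $[C]$, and these curves are dense in $X$. A nef class with $\alpha^5>0$ contains a K\"ahler current which is smooth outside a proper analytic subset [DP04]. It is therefore positive on some torsion curve, hence on $C$.

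(III) {\it For suitable $j$, almost no point lies on a curve.} The differentiable manifold $X$ does not depend on $j$. For $c\in H_2(X,\zed)$ write $\int_c\theta_q=\langle q,w_c\rangle$ with $w_c$ imaginary, and choose $j$ not proportional to any non-zero $w_c$. If $c$ is the class of a curve, then $w_c$ is orthogonal to $j^\perp$, so $w_c=0$. Hence $\theta_j$ vanishes on every curve.

Let $C'$ be the normalisation of an irreducible curve in $X$. The $\bH$-coordinate is then a constant $x$ on the universal cover of $C'$. As ${\cal H}\times\bC^4$ contains no compact curve, the image of $\pi_1(C')$ contains some $(g,\lambda)\neq(1,0)$, and $gx+\lambda=x$ in $\bH$. Since $D$ is a division algebra and embeds in $\bH$, we get $g\neq1$ and $x=(1-g)^{-1}\lambda\in D$. So all curves lie in the image of ${\cal H}\times M_2(\bR)\times D$, which has measure zero.

(IV) By (III), a map from $X$ with Moishezon fibers is generically finite, so it cannot contract the dense set of torsion curves. Thus (0.2)(1) fails for $X$, and by restriction it fails for $X\times\bP_{n-5}$ with $n>5$. On this product, the sum of $[C]$ and the class of a line has defect $4$. But through almost every point there is no Moishezon subvariety of codimension less than $5$. This proves (0.5).}
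\end{example}

In (0.2)(2), a rational point cannot be replaced by a real combination of Hodge classes.

\begin{example} {\rm Let $K=\bQ(\sqrt[3]2)$ and $V=K^2$. The group $G=SL_2(\bR)\times SL_2(\bC)$ acts on $V_\bR=\bR^2\oplus\bC^2$ and contains $SL_2(K)$ as a dense subgroup. Let $I=(I_1,I_2)$ be a very general $G$-conjugate of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and let $A$ be the quotient of $(V_\bR,I)$ by a lattice in $V$.

The conjugates of the circle $e^{tI}$ generate $G$. So the Hodge substructures and Hodge classes of $A$ are exactly the $G$-invariant rational subspaces and classes. In particular $A$ has no non-trivial subtorus. It has no polarization either, since a $G$-invariant form cannot be positive both for $I$ and for its conjugate $(I_1,-I_2)$. Hence the threefold $A$ contains no curve.

On the other hand, the line $\bigwedge^2\bR^2\subset H_2(A,\bR)$ is fixed by $G$, so it lies in the real span of the Hodge classes. One of its two rays belongs to $\sK^*(A)$.}
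\end{example}

Finally, the dual K\"ahler cone and its rational points do not determine the algebraic dimension.

\begin{example} {\rm Let $A$ be a $2$-torus with $a(A)=0$, let $L\in{\rm Pic}^0(A)$, and consider $p:X_L=\bP(\sO\oplus L)\to A$. The rational cohomology ring and its Hodge decomposition do not depend on $L$. Since $L$ is unitary flat, the tautological class $\xi$ contains a semi-positive form which is positive on the fibers and zero on the two obvious sections. So for all $L$ the K\"ahler cone is $p^*\sK(A)+\bR_{>0}\,\xi$.

For trivial $L$ we have $a(X_L)=1$. In general, the equation of a prime divisor other than the two sections has at least two non-zero coefficients, which are sections of $L^i\otimes L'$ for one line bundle $L'$ and different $i$. As $A$ contains no curve, these bundles are trivial and $L$ is torsion. So $a(X_L)=0$ if $L$ is not torsion. In both cases $Z=A$.}
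\end{example}

\end{document}
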